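\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\Otil}{\tilde O}
\newcommand{\No}{\bar N^{+}}
\newcommand{\Ni}{\bar N^{-}}

\title{Maximal $k$-Vertex-Connected Subgraphs\\ in Matrix Multiplication Time for All $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the \emph{maximal $k$-vertex-connected subgraphs} of an $n$-vertex graph, directed or undirected, can be listed for all values of $k$ at once in $n^{\omega+o(1)}$ randomized time, where $\omega<2.372$ is the matrix multiplication exponent. For unrestricted $k$, earlier algorithms take cubic time, even for a single value of $k$. We also show that the exponent $\omega$ cannot be lowered without lowering it for triangle detection.

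For edge connectivity, our method needs no matrix multiplication. We list the maximal $k$-edge-connected subgraphs of a simple directed graph for all $k$ in $n^{2+o(1)}$ time. For any one $k$, we maintain them under edge deletions in $n^{2+o(1)}$ total update time. The main idea is to watch for small cuts with many randomly placed dynamic flow instances, consulted in an order that limits what their answers reveal about the placement.
\end{abstract}

\section{Introduction}

A graph is \emph{$k$-vertex-connected} if it has more than $k$ vertices and stays connected after the removal of any set of fewer than $k$ vertices. For directed graphs, connected means strongly connected. Given a graph $G=(V,E)$ with $n$ vertices and $m$ edges, we want the inclusion-maximal vertex sets that induce $k$-vertex-connected subgraphs. Following Matula \cite{Mat78}, we call them \emph{$k$-blocks}. Two $k$-blocks may share up to $k-1$ vertices. The hierarchy formed by the blocks for all $k$ is known in network analysis as the cohesive blocking of $G$ \cite{MW03}, and its computation has also been studied in databases \cite{WQZ19}.

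Depth-first search finds the $2$-blocks of an undirected graph in linear time \cite{Tar72}. For directed graphs, Henzinger, Krinninger and Loitzenbauer \cite{HKL15} gave $O(n^2)$ time for $k=2$ and $O(n^3)$ time for any constant $k$, and Chechik et al.~\cite{CHI17} gave $O(m^{3/2})$ time for $k=2$. For general $k$, the standard algorithm finds a vertex cut of size less than $k$ and recurses on both sides. This may take $\Omega(n)$ cut computations. Even with an almost-linear time routine for each of them \cite{LNP21,CKL22}, the total on dense graphs is $n^{3+o(1)}$. To our knowledge, no truly subcubic algorithm was known.

The corresponding problem for edge connectivity asks for the \emph{maximal $k$-edge-connected subgraphs}, which partition $V$. In undirected graphs, Saranurak and Yuan \cite{SY23} compute them, and maintain them under edge deletions, in almost-linear time for $k=\log^{o(1)}n$. Subcubic algorithms for all $k$ are given in \cite{NS23,HKMR25}. In directed graphs the known bounds are $\Otil(n^2)$ for constant $k$ \cite{HKL15} and $k^{O(1)}\cdot\Otil(m^{3/2})$ \cite{CHI17,FNY20}. For large $k$ on dense directed graphs, the best bound was again cubic.

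The question behind this line of work is whether decomposing a graph is any harder than finding one small cut.

\paragraph{Our results.}
We answer this question for dense graphs, with no restriction on $k$. All our algorithms are randomized and correct with high probability.

\begin{theorem}\label{thm:vertex}
There is an algorithm that, given a directed or undirected graph with $n$ vertices, lists its $k$-blocks for all $k\ge1$ in $n^{\omega+o(1)}$ expected time. For any constant $\gamma>0$, the $k$-blocks with at least $(1+\gamma)k$ vertices can be listed for all $k$ in $n^{2+o(1)}$ expected time.
\end{theorem}

In particular, a subgraph of maximum vertex connectivity can be found in $n^{\omega+o(1)}$ time. The next theorem explains why matrix multiplication appears.

\begin{theorem}\label{thm:lower}
Suppose the $k$-blocks of an $n$-vertex undirected graph can be listed in time $T(n)$ for any given $k$. Then triangle detection in $n$-vertex graphs takes $O(T(4n)+n^2)$ time.
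\end{theorem}

No exponent below $\omega$ is known for triangle detection \cite{IR78}. Testing the vertex connectivity of an undirected graph takes almost-linear time \cite{LNP21,CKL22}. So decomposition is strictly harder than testing, unless triangles can be detected in $n^{2+o(1)}$ time. For edge connectivity there is no such gap on dense graphs, even with directions and deletions.

\begin{theorem}\label{thm:edge}
There is an algorithm that, given a simple directed graph with $n$ vertices, lists its maximal $k$-edge-connected subgraphs for all $k\ge 1$ in $n^{2+o(1)}$ expected time. For any given $k$, they can be maintained under edge deletions in $n^{2+o(1)}$ expected total update time. The deletions may depend on the partitions reported earlier.
\end{theorem}

Our bounds depend only on $n$. They do not give almost-linear time on sparse graphs, and we do not handle weights. Recent dynamic algorithms for vertex connectivity \cite{AHKR26} and directed minimum cut \cite{SXZ26} solve a different problem, that of tracking one global value under insertions.

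\paragraph{Previous Approaches and Our Techniques.}
Like earlier algorithms, we repeatedly find a small cut and peel off its smaller side. Saranurak and Yuan \cite{SY23} find these cuts with a dynamic pairwise connectivity structure, which is the source of their restriction on $k$. We also reduce to a dynamic problem, but to a much weaker one. A \emph{monitor} watches one fixed pair of vertices and reports a small cut between them, once. Three difficulties arise.

First, a monitor cannot afford to read the graph. If the small side of a cut has $s$ vertices, then its vertices have degree $O(s)$ in the edge case \cite{HKL15,CQ21}. In the vertex case, their neighborhoods differ in $O(s)$ places \cite{LNP21}. These facts have been used to sparsify static flow problems. Under deletions, however, the sparsified network gains arcs, so decremental flow algorithms do not apply to it directly. We adapt the dual method of van den Brand et al.~\cite{BCK24} to allow this kind of growth.

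Second, the monitors are placed at random, and their answers decide what is deleted next. Later cuts are therefore not independent of the placement. We keep $O(\log n)$ independent samples of monitors and consult a sample only when all earlier ones are silent. A union bound over answer transcripts, as in robust streaming \cite{BJWY22}, shows that each sample is used at least as often as all later ones together. It follows that no cut is missed.

Third, the two sides of a vertex cut overlap. There may be $\Omega(n)$ subproblems with $\Omega(n^2)$ edges each. We represent subproblems by their complements, which have $O(n^2)$ relevant pairs in total, and extract all of them with $O(\log n)$ matrix products.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and states the dynamic flow tool. Sections~\ref{sec:static} and~\ref{sec:dynamic} prove Theorems~\ref{thm:vertex} and~\ref{thm:edge}. Section~\ref{sec:flow} builds the flow tool, and Appendix~\ref{sec:triangle} proves Theorem~\ref{thm:lower}.

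\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a simple directed graph on $V=\{1,\dots,n\}$, and $n$ exceeds a large constant. An undirected edge is treated as two opposite arcs. We write $\partial^+X$ and $\partial^-X$ for the arcs leaving and entering a set $X$, and $\partial X$ for their union. For a real $x$, let $x^+=\max(x,0)$ and $x^-=\max(-x,0)$. We abort any run that exceeds a large polynomial time bound, so error events of sufficiently small probability do not affect expected running times.

We work inside a current set $U\subseteq V$ with a current threshold $k$. A vertex of $U$ is \emph{weak} if its in-degree or out-degree in $G[U]$ is less than $k$. For $v\in U$, let $\No(v)$ be the set of $w\in U\setminus\{v\}$ with $(v,w)\notin E$. Let $\Ni(v)$ be the set of $w\in U\setminus\{v\}$ with $(w,v)\notin E$. The \emph{excess} of $(U,k)$ is $|U|-k$. A vertex is not weak exactly when both of its sets have fewer than $|U|-k$ elements.

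A \emph{$k$-split} of $U$ is a pair $(L,R)$ of disjoint nonempty subsets of $U$ such that no arc goes from $L$ to $R$ and $|U\setminus(L\cup R)|<k$. Equivalently, the last condition is
\begin{equation}\label{eq:split}
|L|+|R|>|U|-k.
\end{equation}
If $|U|>k$, then $G[U]$ is $k$-vertex-connected if and only if $U$ has no $k$-split.

Our monitors are built on the following problem.

\begin{definition}[Partially open network]
A \emph{network} is a directed graph whose nodes are \emph{open} or \emph{closed}, where only open nodes have outgoing arcs. It has an open source $t$ and an integer threshold $\kappa$. A set $X$ of open nodes is \emph{deficient} if $t\in X$ and $|\partial^+X|<\kappa$. An \emph{update} does one of the following:
\begin{itemize}
\item delete an arc;
\item increase $\kappa$ by one;
\item open a closed node and insert all of its outgoing arcs.
\end{itemize}
The network has \emph{size} $M$ if $M$ bounds the number of nodes, the number of arcs ever present, the number of updates, and $|\kappa|$.
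\end{definition}

A deficient set stays deficient under every update.

\begin{lemma}\label{lem:flow}
There is a deterministic algorithm that processes the updates to a network of size $M$ in $M^{1+o(1)}$ total time and returns a deficient set as soon as one exists.
\end{lemma}

Without the third kind of update, this is a special case of decremental thresholded flow \cite{BCK24}. We prove Lemma~\ref{lem:flow} in Section~\ref{sec:flow}, using the main data structure of that paper.

\begin{theorem}[Dynamic min-ratio cut \cite{BCK24}]\label{thm:ratio}
Let $H$ be an undirected graph with $O(M)$ vertices and edges. Let its edge weights $u_e$ lie in $[M^{-O(1)},M^{O(1)}]$, and let its vertex values $g_v$ sum to zero. For some $1\le\alpha\le M^{o(1)}$ and any $\varepsilon\in(0,1)$, there is a deterministic data structure that maintains vertex potentials $y$ and supports the following operations in $M^{o(1)}/\varepsilon$ amortized time.
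\begin{itemize}
\item Insert an isolated vertex, insert or delete an edge, transfer an amount of $g$ between two vertices, or read a potential.
\item \textsc{Query}: for an implicit vertex set $C$, return $g(C)\le0$ and a number $\bar u\ge u(\partial C)$ such that $g(C)/\bar u\le\alpha^{-1}\min_X g(X)/u(\partial X)$.
\item \textsc{Move}$(\eta)$, for $0<\eta\le1/\bar u$: add $\eta$ to the potentials on $C$, up to a common shift of all potentials. Then report a set of edges. This set includes every $e=\{v,w\}$ for which $u_e(y_v-y_w)$ has changed by more than $\varepsilon$ since $e$ was inserted or last reported.
\end{itemize}
\end{theorem}

\section{The Static Algorithm}\label{sec:static}

This section proves Theorem~\ref{thm:vertex}. A \emph{task} is a pair $(U,k)$ with positive excess. We start from the task $(V,1)$ and proceed in rounds. Each round replaces every task by tasks of at most half its excess, without increasing the total excess. We first give three tools, then the algorithm and its analysis.

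The first tool prepares all tasks of a round together.

\begin{lemma}\label{lem:lists}
Given tasks of total excess at most $n$, we can find the weak vertices of every task, and list $\No(v)$ and $\Ni(v)$ for all its other vertices $v$, in $n^{\omega+o(1)}$ expected time.
\end{lemma}

\begin{proof}
We treat $\No$; the other direction is symmetric. Work modulo a prime $p\in(n,2n]$. Let $A[v,w]=1$ if $v\ne w$ and $(v,w)\notin E$, and let $A[v,w]=0$ otherwise. For each task $(U,k)$ of excess $\sigma$ and each $j\in\{0,\dots,\sigma\}$, form the column with entry $w^j$ at each $w\in U$ and $0$ elsewhere. There are at most $2n$ columns. Multiplying $A$ by them gives all the sums $\sum_{w\in\No(v)}w^j$.

The sum for $j=0$ is $|\No(v)|$. If it is at least $\sigma$, then $v$ is weak. Otherwise, Newton's identities determine $\prod_{w\in\No(v)}(x-w)$ from the other sums. Computing this polynomial and its roots takes $\Otil(\sigma)$ expected time \cite{BFSS06,GG13}. Over all tasks and vertices, this is $\Otil(n^2)$.
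\end{proof}

For the second tool, consider a pair $(U,k)$ with $|U|=N$ and excess between $1$ and $\sigma$. Suppose that all sets $\No(v)$ and $\Ni(v)$ are given and have size less than $\sigma$. The pair then undergoes $O(\sigma)$ vertex deletions and increments of $k$, which we call its \emph{history}.

\begin{lemma}\label{lem:monitor}
For any $t\in U$, $r\in\No(t)$ and $1\le s\le2\sigma$, we can run a \emph{monitor} $(t,r,s)$ that at each time is either silent or \emph{rings}. It has the following properties.
\begin{enumerate}
\item When it rings, it offers a $k$-split $(L,R)$ of the current $U$ with $t\in L$ and $r\in R$.
\item It rings whenever no vertex is weak and some $k$-split $(L,R)$ has $t\in L$, $r\in R$ and $|L|\le s$.
\item Its behavior is a deterministic function of $(t,r,s)$ and the history.
\end{enumerate}
Any set of monitors can be simulated, correctly with high probability, in $\Otil(N\sigma)$ time plus $\sigma s\cdot n^{o(1)}$ expected time per monitor. The history may depend on the monitors' answers.
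\end{lemma}

\begin{proof}
The monitor is silent forever once $t$ or $r$ is deleted. Until then, let $P=\Ni(r)$ and $Q=\No(t)$, so that $t\in P$ and $r\in Q$. Call $v\in P\setminus\{t\}$ \emph{close} if the symmetric difference $\Delta(v)=\No(v)\triangle\No(t)$ has at most $2s$ elements. Deletions only shrink $\Delta(v)$, so a close vertex stays close.

The monitor applies Lemma~\ref{lem:flow} to the following network, with source $t$ and threshold $\kappa=k-|U\setminus(P\cup Q)|$.
\begin{itemize}
\item Each $w\in(P\cup Q)\setminus\{t,r\}$ has an open node $w_{\rm in}$, a node $w_{\rm out}$, and an arc $(w_{\rm in},w_{\rm out})$. If $w\notin Q$, there is also an arc $(t,w_{\rm in})$.
\item The node $v_{\rm out}$ is opened when $v$ becomes close. Its arcs go to $w_{\rm in}$ for all out-neighbors $w\in Q$ of $v$. These vertices $w$ lie in $\Delta(v)$, and none of them is $r$ because $v\in P$.
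\end{itemize}
Deleting a vertex of $P\cup Q$ deletes the arcs at its two nodes. Deleting any other vertex, or incrementing $k$, increases $\kappa$ by one. We pass on updates in a fixed order, which gives property~3. Since $\kappa=|P\cup Q|-(|U|-k)$, the network has size $O(\sigma s)$. The monitor rings once a deficient set $X$ has been found.

\emph{Property 1.} Let $S$ consist of $U\setminus(P\cup Q)$ and all $w$ such that $w_{\rm in}$ or $w_{\rm out}$ is the head of a current arc leaving $X$. Then $|S|<k$ and $t,r\notin S$. Put
\[
L=\{t\}\cup\{v\in U\setminus S: v_{\rm out}\in X\},\qquad R=U\setminus(S\cup L).
\]
The nodes of $X$ are open, so $L\subseteq P$ and $r\in R$. Consider an arc $(v,w)$ of $G[U]$ with $v\in L$ and $w\notin S\cup\{t\}$. Then $w\in P\cup Q$, and $w\ne r$ because $v\in P$. If $w\notin Q$, the network has the arc $(t,w_{\rm in})$. If $w\in Q$, then $v\neq t$ and the network has the arc $(v_{\rm out},w_{\rm in})$. In both cases the tail is in $X$. Since $w\notin S$, we get $w_{\rm in}\in X$, and then $w_{\rm out}\in X$. Hence $w\in L$, and $(L,R)$ is a $k$-split. It can be computed in $O(\sigma s)$ time.

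\emph{Property 2.} Let $(L,R)$ be such a split. Then $L\subseteq P$ and $R\subseteq Q$. For each $v\in L$, the set $\No(v)$ contains $R$ and has fewer than $|U|-k$ elements. By \eqref{eq:split}, $|\No(v)\setminus R|<|L|\le s$. This also holds for $v=t$, so every vertex of $L\setminus\{t\}$ is close.

Let $S'=(P\cup Q)\setminus(L\cup R)$, so that $|S'|<\kappa$. Let $X$ consist of $t$, both nodes of each vertex in $L\setminus\{t\}$, and $w_{\rm in}$ for each $w\in S'$. These nodes are open, and the only arcs leaving $X$ are $(w_{\rm in},w_{\rm out})$ for $w\in S'$. So $X$ is deficient.

\emph{Detecting close vertices.} Choose a random order of $U$, and give each vertex a random label of $O(\log n)$ bits. Store each set $\No(v)$ in a binary trie over the positions in this order. Each trie node holds the XOR of the labels below it. The tries are shared by all monitors and take $\Otil(N\sigma)$ time to build and maintain. By comparing the tries of $v$ and $t$, we can find the next element of $\Delta(v)$ after a given position in $O(\log n)$ time.

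For each $v\in P\setminus\{t\}$, the monitor lists the first $2s+1$ elements of $\Delta(v)$. When a listed element is deleted, it fetches the next one. When fewer than $2s+1$ elements remain, $v$ is close and $\Delta(v)$ is known.

The error-free execution does not depend on the order or the labels. So with high probability no two distinct sets that it compares have the same XOR. To bound the time, fix its deletion order and extend it to all of $U$. The $i$-th last element of the initial $\Delta(v)$ to be deleted is listed only if it is among the first $2s+1$ of the last $i$ elements in the random order. This has probability at most $(2s+1)/i$. Hence $O(s\log n)$ elements are listed for each $v$ in expectation.
\end{proof}

The third tool shows that random monitors can be trusted even though their answers drive the history. We state it abstractly, since we use it twice.

Let $\mathcal M$ be an ordered set of at most $n^3$ monitors, with a probability $p(\mu)$ for each $\mu\in\mathcal M$. A \emph{sample} contains each $\mu$ independently with probability $p(\mu)$. Draw $J=\lceil4\log_2n\rceil$ independent samples. A process makes at most $n^3$ \emph{checks}. At each check, the history determines a set of \emph{violations}, which monitors ring, and which violation each ringing monitor offers. The process \emph{selects} the violation offered by the first ringing monitor in the first sample that has one. If no sampled monitor rings, it selects nothing. Apart from these selections, the process is deterministic.

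\begin{lemma}\label{lem:sample}
Let $b\ge7$. Suppose that at every check each violation $C$ has a set $W(C)\subseteq\mathcal M$ of \emph{witnesses}, determined by $C$ and the history, such that
\begin{enumerate}
\item[(a)] every monitor in $W(C)$ rings;
\item[(b)] a fresh sample avoids $W(C)$ with probability at most $n^{-b}$;
\item[(c)] if $C$ is selected, no monitor in $W(C)$ is a witness at a later check.
\end{enumerate}
Then, with probability at least $1-2Jn^{-b}$, the process selects a violation at every check where one exists.
\end{lemma}

\begin{proof}
Call a check a \emph{miss} if a violation exists and none is selected. Stop the process at the first miss. At that check, pick a violation by a fixed rule and regard it as selected by a fictitious sample $J+1$. Let $a_j$ be the number of selections made by sample $j$, and let $a_{>j}=\sum_{i>j}a_i$. We claim that for each $1\le j\le J$,
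\begin{equation}\label{eq:halve}
\Pr[a_{>j}>a_j]\le2n^{-b}.
\end{equation}

Fix all samples except sample $j$. Its \emph{transcript} lists the checks at which it makes the selection, together with the monitors used. There are at most $n^{6a}$ transcripts of length $a$. The transcript determines the whole execution, because at every unlisted check the outcome is decided by the other samples.

Fix a transcript of length $a$ whose execution has $a_{>j}>a$. Let $C_1,\dots,C_{a+1}$ be the first violations selected by samples after $j$ in that execution. Their witness sets are now fixed, and they are disjoint by (c). If this is the true transcript, then sample $j$ is silent at those $a+1$ checks. By (a), it avoids all $a+1$ witness sets. By (b) and independence, this has probability at most $n^{-b(a+1)}$. Summing over transcripts gives $\sum_{a\ge0}n^{6a-b(a+1)}\le2n^{-b}$, which proves \eqref{eq:halve}.

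So with probability at least $1-2Jn^{-b}$, we have $a_{>j-1}\ge2a_{>j}$ for all $1\le j\le J$. A miss would give $a_{>J}=1$ and hence $a_{>0}\ge2^J>n^3$, which is impossible.
\end{proof}

Algorithm~\ref{alg:peel} processes one task of initial excess $\sigma$. Its set $\mathcal M$ consists of all monitors $(t,r,s)$ with $s\le2\sigma$ a power of two, both for $G$ and for the reverse of $G$. For a large constant $b$, we set
\begin{equation}\label{eq:prob}
p(t,r,s)=\min\Big\{1,\frac{8b\ln n}{s\sigma}\Big\}.
\end{equation}
Only sampled monitors are run. A created pair whose excess is not positive is discarded.

\begin{algorithm}[h]
\caption{$\textsc{Peel}(U,k)$}\label{alg:peel}
\DontPrintSemicolon
\KwIn{A task $(U,k)$, prepared by Lemma~\ref{lem:lists}.}
\KwOut{Some blocks, and tasks for the next round.}
$\sigma\gets|U|-k$.\;
Delete the weak vertices found by Lemma~\ref{lem:lists} from $U$ and from all lists.\;
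\lIf{$|U|-k>\sigma/2$}{draw $J$ samples and start their monitors}
\While{$|U|-k>\sigma/2$}{
  \uIf{some vertex is weak}{delete it from $U$.}
  \uElseIf{some sampled monitor rings\label{line:check}}{
    Select a $k$-split as in Lemma~\ref{lem:sample}. Call its sides $A$ and $B$, with $|A|\le|B|$.\;
    Create the task $(U\setminus B,k)$ and set $U\gets U\setminus A$.\label{line:split}\;
  }
  \Else{output $U$ as a $k$-block and set $k\gets k+1$.\label{line:output}}
}
Create the task $(U,k)$.\;
\end{algorithm}

\paragraph{Correctness.}
We first show that no split is overlooked.

\begin{lemma}\label{lem:connected}
With high probability, $G[U]$ is $k$-vertex-connected whenever Line~\ref{line:output} is reached.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sample} to one call. The checks are the tests in Line~\ref{line:check}, and the violations are the $k$-splits. Consider a split $(L,R)$ with $|L|\le|R|$; the other case uses the reverse graph. Let $s$ be the power of two with $s/2<|L|\le s$. Since $L\subseteq\Ni(r)$ for any $r\in R$, we have $s\le2\sigma$. The witnesses are the monitors $(t,r,s)$ with $(t,r)\in L\times R$.

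No vertex is weak at a check, so (a) follows from Lemma~\ref{lem:monitor}. By \eqref{eq:split} and the loop condition, $|R|>\sigma/4$. There are thus more than $s\sigma/8$ witnesses, and (b) follows from \eqref{eq:prob}. Selecting the split deletes one of its sides, which gives (c).

So with high probability $U$ has no $k$-split at Line~\ref{line:output}, and $|U|>k$ by the loop condition. A union bound covers all calls, of which there are $O(n\log n)$ as shown below.
\end{proof}

Assume this event. View the successive pairs $(U,k)$ as a tree that branches at Line~\ref{line:split}. Let $K\subseteq U$ induce a $k'$-vertex-connected graph with $k'\ge k$. Then $K$ contains no weak vertex. It cannot meet both sides of a $k$-split, because the split would restrict to a $k'$-split of $K$. It cannot avoid both sides either, because $|K|>k$. Hence $K$ survives every deletion of weak vertices, and it lies in exactly one child of every branching.

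\emph{Every output is a block.} Suppose $U$ is output at threshold $k$, and let $K\supseteq U$ induce a $k$-vertex-connected graph. Thresholds on the path from the root to this output are at most $k$. At each branching on the path, the child containing $K$ also contains $U$, so it is the child on the path. Thus $K\subseteq U$.

\emph{Every block is output once.} Let $K$ be a $k$-block. Follow the unique path of pairs containing $K$ while the threshold is at most $k$. These pairs have positive excess, so none is discarded. Each loop iteration lowers the excess, so the threshold eventually passes from $k$ to $k+1$. At that moment a $k$-vertex-connected superset of $K$ is output, and it must equal $K$.

\paragraph{Running Time.}
Let $e\le\sigma$ be the current excess at Line~\ref{line:split}. Since $|A|+|B|>e$, the new task has excess $e-|B|<\sigma/2$, and
\[
(e-|A|)^++(e-|B|)^+\le e-1.
\]
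Every other iteration lowers the excess by one. So a call makes at most $\sigma$ iterations. The tasks it creates have excess at most $\sigma/2$ each and at most $\sigma$ in total. Consequently there are $O(\log n)$ rounds, each with total excess at most $n$. The same accounting shows that fewer than $n$ blocks are output over all $k$.

Consider a call with $|U|=N$. Each side of a split has fewer than $\sigma$ vertices, so the loop deletes $O(\sigma)$ vertices. Maintaining the lists, scanning for weak vertices, and writing outputs and tasks take $\Otil(N\sigma)$ time. There are at most $N\sigma$ nonadjacent ordered pairs. By \eqref{eq:prob}, the expected number of sampled monitors with a given $s$ is $\Otil(N/s)$. By Lemma~\ref{lem:monitor}, the call takes $N\sigma\cdot n^{o(1)}$ expected time.

The calls of one round therefore take $n^{2+o(1)}$ time, and their preparation takes $n^{\omega+o(1)}$ time. This proves the first part of Theorem~\ref{thm:vertex}.

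For the second part, discard every task with $|U|<(1+\gamma)k$. No task on the path to a wanted block is lost. The remaining tasks have $N\le(1+1/\gamma)\sigma$. We can prepare them directly from the adjacency matrix in $O(N^2)=O(N\sigma)$ time each, without Lemma~\ref{lem:lists}. This completes the proof of Theorem~\ref{thm:vertex}.

\section{The Decremental Algorithm}\label{sec:dynamic}

We now prove Theorem~\ref{thm:edge}. A \emph{$k$-cut} of $U$ is a partition $(L,R)$ of $U$ into nonempty sets with fewer than $k$ arcs from $L$ to $R$. The graph $G[U]$ is $k$-edge-connected if $U$ has no $k$-cut. The following standard fact takes the place of closeness.

\begin{lemma}\label{lem:degree}
If no vertex is weak and $(L,R)$ is a $k$-cut, then every vertex of $L$ has out-degree less than $2|L|$ in $G[U]$.
\end{lemma}

\begin{proof}
Each vertex of $L$ sends at least $k-|L|+1$ arcs to $R$. If $|L|\le k$, the cut has at least $|L|(k-|L|+1)\ge k$ arcs, a contradiction. So $k<|L|$, and every out-degree in $L$ is less than $|L|+k$.
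\end{proof}

For distinct $t,r\in U$, the monitor $(t,r,s)$ now applies Lemma~\ref{lem:flow} to a network on the node set $U$, with source $t$ and $\kappa=k$. Each open node has its outgoing arcs in $G[U]$. The node $r$ stays closed, and every node other than $t$ and $r$ is opened once its out-degree is at most $2s$.

While $t,r\in U$, a deficient set $X$ gives the $k$-cut $(X\cap U,U\setminus X)$, which the monitor offers. By Lemma~\ref{lem:degree}, the monitor rings whenever no vertex is weak and some $k$-cut has $t\in L$, $r\in R$ and $|L|\le s$.

In this section a task is any pair $(U,k)$, and $\sigma$ denotes the initial size of $U$. If $\sigma\le k$, we break $U$ into singletons. Otherwise we sample monitors for $G$ and its reverse according to \eqref{eq:prob}. While $|U|>\sigma/2$, we apply the first applicable rule below.
\begin{enumerate}
\item If a vertex is weak, split it off as a singleton.
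\item If a sampled monitor rings, select a $k$-cut as in Lemma~\ref{lem:sample}. Split off its smaller side as a new task.
\item Otherwise, $U$ is a part of the partition for $k$. In the static algorithm, output it and increment $k$. In the decremental algorithm, wait for the next deletion of an arc inside $U$.
\end{enumerate}
When the loop ends, the remaining pair $(U,k)$ becomes a new task. The static algorithm starts from $(V,1)$. The decremental algorithm starts from $(V,k)$, and after each deletion it runs until all tasks are waiting.

\paragraph{Correctness.}
The correct partition is a function of the graph. We may therefore fix the deletion sequence that the adversary would produce if all answers were correct, and bound the probability of a first error on that sequence.

Apply Lemma~\ref{lem:sample} to each task, conditioning on the execution before it starts. There are $O(n^2)$ checks. Define the witnesses of a $k$-cut as in Lemma~\ref{lem:connected}. The larger side has more than $\sigma/4$ vertices, and a selected cut loses its smaller side. So (a), (b) and (c) hold as before. With high probability, Rule~3 is applied only when $G[U]$ is $k$-edge-connected.

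Rules~1 and~2 cut only along $k$-cuts. They never separate two vertices of a $k'$-edge-connected subgraph with $k'\ge k$. Neither does breaking a set of at most $k$ vertices, since $G$ is simple. Hence the reported parts are maximal.

\paragraph{Running Time.}
Within a task, $k$ never exceeds $\sigma$, and each monitor's network has size $O(\sigma s)$. We forward an arc deletion only to the monitors that hold the arc. The expected number of monitors with a given $s$ is $\Otil(\sigma/s)$. So a task takes $\sigma^2n^{o(1)}$ expected time.

The tasks it creates are disjoint and have at most $\sigma/2$ vertices each. Thus the sum of $\sigma^2$ over all tasks is $O(n^2)$. Labeling every part by its smallest vertex costs $O(n)$ per split and $O(n^2)$ in total. This completes the proof of Theorem~\ref{thm:edge}.

\section{Finding Deficient Sets}\label{sec:flow}

It remains to prove Lemma~\ref{lem:flow}. As in \cite{BCK24}, we decrease a convex function of node potentials by min-ratio cut steps. We choose the function so that opening a node barely increases it. We may assume that $M$ exceeds a large constant.

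Merge all closed nodes into one node $z$. Give each arc of the network capacity $c_e=1$. For every open node $v$, add an \emph{auxiliary} arc $(z,v)$ of capacity $M^2$. There are at most $2M$ arcs in all.

We keep potentials $y$ with $y_z=0$. Initially $y=0$. A newly opened node starts at potential $0$, and its incoming arcs are moved from $z$ to it. These normalizations only require subtracting the potential of $z$ and a stored offset from the values held by the data structure.

Let $\psi(x)=x^+-\ln(2+|x|)$ and $d=\kappa-\frac12$. For an arc $e=(v,w)$, let $\delta_e=y_v-y_w$, and define
\[
\Phi=\sum_e\psi(c_e\delta_e)-d\,(y_t-y_z),\qquad f_e=c_e\psi'(c_e\delta_e),\qquad \ell_e=\frac{1}{2/c_e+|\delta_e|}.
\]
The function $\psi$ is continuously differentiable, and direct calculation gives
\begin{equation}\label{eq:slack}
\ell_e=\min\{f_e,c_e-f_e\},\qquad \frac{df_e}{d\delta_e}=\ell_e^2.
\end{equation}

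Let $\tilde\delta_e,\tilde f_e,\tilde\ell_e$ be the values when $e$ was inserted or last \emph{refreshed}. We run Theorem~\ref{thm:ratio} on the underlying undirected graph, with $\varepsilon=1/(24\alpha)$ and
\[
u_e=\tilde\ell_e+\frac1{8M},\qquad g(X)=\tilde f(\partial^+X)-\tilde f(\partial^-X)-d\,\big(\mathbf 1[t\in X]-\mathbf 1[z\in X]\big).
\]
The \emph{drift} of $e$ is $u_e|\delta_e-\tilde\delta_e|$. Initially and after each update, we repeat the following steps.
\begin{enumerate}
\item Call \textsc{Query}. If $g(C)/\bar u>-1/\alpha$, report that no set is deficient and wait for the next update.
\item Otherwise, call \textsc{Move}$(\varepsilon/\bar u)$. Refresh every reported arc whose drift exceeds $\varepsilon$.
\item If $Z=\lceil1000\alpha^2M\ln M\rceil$ moves have been made in total, return a deficient set of the form $X_\theta=\{v:y_v>\theta\}$ with $0\le\theta<y_t$, and halt.
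\end{enumerate}

\paragraph{Correctness.}
The next three lemmas justify Steps~1 and~3.

\begin{lemma}
A report in Step~1 is correct.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:ratio}, $g(X)\ge-u(\partial X)$ for every $X$. Let $X$ be a set of open nodes containing $t$. No auxiliary arc leaves $X$. By \eqref{eq:slack},
\[
\kappa-\tfrac12=\tilde f(\partial^+X)-\tilde f(\partial^-X)-g(X)
\le\sum_{e\in\partial^+X}(\tilde f_e+\tilde\ell_e)-\sum_{e\in\partial^-X}(\tilde f_e-\tilde\ell_e)+\tfrac14\le|\partial^+X|+\tfrac14.
\]
Since $\kappa$ is an integer, $|\partial^+X|\ge\kappa$.
\end{proof}

\begin{lemma}\label{lem:progress}
Each move decreases $\Phi$ by at least $1/(48\alpha^2)$.
\end{lemma}

\begin{proof}
An arc has drift at most $\varepsilon$ after it is inserted or its report is processed. So every drift is at most $2\varepsilon$ before a move and at most $3\varepsilon$ during it. In this range,
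\[
1/\ell_e\ge1/\tilde\ell_e-3\varepsilon/u_e\ge1/(2u_e).
\]
By \eqref{eq:slack}, $|f_e-\tilde f_e|\le(2u_e)^2\cdot3\varepsilon/u_e=12\varepsilon u_e$. Throughout the move, the derivative of $\Phi$ in the direction $\mathbf 1_C$ is therefore at most
\[
g(C)+12\varepsilon\,u(\partial C)\le-\bar u/(2\alpha).
\]
The step length is $\varepsilon/\bar u$, so $\Phi$ decreases by at least $\varepsilon/(2\alpha)$.
\end{proof}

\begin{lemma}
After $Z$ moves, some $X_\theta$ with $0\le\theta<y_t$ is deficient.
\end{lemma}

\begin{proof}
The auxiliary arcs make the graph connected. A move has $g(C)<0$, so $\partial C\neq\emptyset$ and $\bar u\ge1/(8M)$. Hence it changes each potential by at most $M$. Since $Z\le M^2$, we always have $|y_v|\le M^3$, and so $\ln(2+|c_e\delta_e|)\le6\ln M$ for every arc.

Consider a time at which no such $X_\theta$ is deficient. Each of these sets consists of open nodes and contains $t$. So the non-auxiliary arcs satisfy
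\[
\sum_e\delta_e^+\ge\int_0^{y_t^+}|\partial^+X_\theta|\,d\theta\ge d\,y_t^+.
\]
The auxiliary arc into $v$ has $(c_e\delta_e)^+=M^2y_v^-$. Since $|d|\le M+1$, we obtain
\begin{equation}\label{eq:lower}
\Phi\ge(M^2-M-1)\sum_vy_v^--12M\ln M.
\end{equation}

We show by induction that the updates increase $\Phi$ by at most $8M\ln M$ in total. Initially $\Phi\le0$. Just before an update, no set is deficient, and $\Phi\le8M\ln M$ by induction. So \eqref{eq:lower} gives $y_v\ge-1$ for all $v$. Consider the three kinds of update.
\begin{itemize}
\item Deleting an arc removes a term that is at least $-6\ln M$.
\item Increasing $\kappa$ adds $-y_t\le1$.
\item Opening $v$ at potential $0$ leaves the terms of its incoming arcs unchanged. Its auxiliary arc adds $\psi(0)<0$. Each new arc $(v,w)$ adds $\psi(-y_w)\le y_w^-\le1$.
\end{itemize}
There are at most $M$ deletions, $M$ increments and $M$ new arcs. The total increase is thus at most $6M\ln M+2M\le8M\ln M$, as claimed.

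By Lemma~\ref{lem:progress}, after $Z$ moves we have $\Phi\le8M\ln M-Z/(48\alpha^2)<-12M\ln M$. So \eqref{eq:lower} fails, and some $X_\theta$ is deficient.
\end{proof}

\paragraph{Running Time.}
A move increases the sum of all drifts by at most $\varepsilon$, and a refresh lowers it by more than $\varepsilon$. So there are at most $Z$ refreshes. Apart from refreshes, each arc is inserted, moved away from $z$, and deleted at most once. We therefore make $O(M+Z)$ operations, which take $M^{1+o(1)}$ time by Theorem~\ref{thm:ratio}. The set in Step~3 is found by sorting the potentials and sweeping over $\theta$. The estimates tolerate inverse-polynomial rounding errors, so $O(\log M)$-bit numbers suffice. This completes the proof of Lemma~\ref{lem:flow}.

\appendix
\section{Relationship with Triangle Detection}\label{sec:triangle}

We prove Theorem~\ref{thm:lower}. The reduction uses the link between triangles and neighborhoods that form cliques, which underlies the hardness results for simplicial vertices in \cite{KS06}.

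Let $H$ be an undirected graph on a set $W$ of $n$ vertices. Start $G$ with the complement of $H$, and add a clique $Y$ of $n$ new vertices, each adjacent to all of $W$. For each $x\in W$, let $S_x$ consist of the neighbors of $x$ in $H$ and enough vertices of $Y$ to make $|S_x|=n$. Add two adjacent vertices $x'$ and $x''$, and join both to $S_x$. The graph $G$ has $4n$ vertices. Set $k=n+1$.

Suppose a set $K\ni x'$ induces a $k$-vertex-connected graph. Since $x'$ has degree exactly $k$, the set $K$ contains $S_x\cup\{x',x''\}$. It contains nothing else, for otherwise the $k-1$ vertices of $S_x$ would disconnect it. So $|K|=k+1$, which forces $K$ to be a clique. Conversely, if $S_x$ is a clique, then $S_x\cup\{x',x''\}$ is $k$-vertex-connected.

Finally, $S_x$ is a clique in $G$ exactly when $x$ lies in no triangle of $H$. Hence $H$ has a triangle if and only if some $x'$ belongs to no $k$-block of $G$. \qed

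\end{document}
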